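\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ssection}[1]{\medskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\vac}{|0\rangle}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\bh}{\mathbf h}
\newcommand{\ex}{\Psi_{\mathrm{ex}}}
\newcommand{\ap}{\Psi_{\mathrm{ap}}}
\newcommand{\He}{H_{\mathrm{eff}}}
\newcommand{\Hr}{\mathcal H_{\mathrm{red}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\done}{\hfill$\Box$\medskip}

\title{\Large Exact Evolution versus the Boltzmann Equation for a Fast Atom in a Gross--Pitaevskii Condensate}
\author{Claude}
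\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons on a fixed three-dimensional torus with the Gross--Pitaevskii interaction $N^2v(N\cdot)$. Initially the gas is condensed, and one atom has a momentum $k$ of size $N^\theta$, $3/4<\theta<1$. For almost every height of the torus and most $k$, we prove that the momenta of the atoms at time $\tau N^{1-\theta}$ converge in law to those of a collision cascade, for every $\tau\geq0$. The mean density of the cascade solves the hard-sphere Boltzmann equation linearized at the condensate, with cross section determined by the scattering length. We also compute the limiting error of the approximation by pair excitations, which breaks down at exactly this time scale. On the cubic torus, in contrast, the fast atom does not collide at this time scale unless the scattering length lies in a discrete set.
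\end{abstract}

\ssection{1. Introduction}

This paper concerns the long-time dynamics of a Bose--Einstein condensate, at the stage where collisions take over from the coherent evolution. In experiments one can give some atoms of a condensate a large momentum and observe their collisions with the atoms at rest \cite{KSOD}. Kinetic theory describes these collisions by an irreversible Boltzmann equation \cite{ZNG}, and the resulting finite lifetime of an excitation is known as Beliaev damping \cite{Bel}. We want to deduce this description from the Schr\"odinger equation
\begin{equation}\label{schr}
i\partial_t\ex=H_N\ex,\qquad H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1N\sum_{i<j}N^{3\beta}v\big(N^\beta(x_i-x_j)\big),\qquad 0\leq\beta\leq1,
\end{equation}
for symmetric wave functions. The Gross--Pitaevskii regime $\beta=1$ models a dilute gas with rare but strong collisions.

To leading order the condensate follows a nonlinear Schr\"odinger equation; see \cite{ESY} for $\beta=1$. An approximation in norm must also include pair excitations. Following an idea of Wu \cite{Wu}, such an approximation was constructed in \cite{GMM} for $\beta=0$, in \cite{GM} for $\beta<1/3$, and by Kuz \cite{Kuz} for $\beta<1/2$. The range $\beta<1$ was reached in \cite{BCS,BNNS} and the endpoint $\beta=1$ in \cite{COS}. The corresponding spectral theory on the torus is developed in \cite{BBCS}. For $\beta=0$, the growth of the error in time has recently been studied in \cite{NRS,BBM}. In these works the excitations evolve under a quadratic Hamiltonian, so they have an infinite lifetime.

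Less is known about collisions. The damping rate is computed in \cite{DLN,DP} by applying the Fermi golden rule to an effective Hamiltonian. Chen and Hott \cite{CH} derive Boltzmann collision terms near a condensate in the mean-field scaling, as small corrections to the quadratic evolution. Kinetic times, at which the collision term has an effect of order one, have been reached for a particle in a random potential \cite{EY}, for weakly nonlinear waves with random data \cite{LS,DH}, and for weakly interacting fermions \cite{MNST}.

Here we derive a collision term from \eqref{schr} with $\beta=1$, for all kinetic times and with no smallness assumption on $v$. To our knowledge no kinetic equation has been derived in this regime before. The volume is fixed and the spectrum of $H_N$ is discrete, so the irreversible behavior has to come from the distribution of the energy levels. We show that it does depend on the shape of the torus. The results and the plan of the proof are given in the next section.

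\ssection{2. Earlier Results and General Strategy}

From now on $\beta=1$, and $v\geq0$ is bounded, radial, compactly supported and not almost everywhere zero. Put $V=N^2v(N\cdot)$. For $\alpha>0$, the torus and its momentum lattice are
\[
\T=\R^3/(2\pi\Z^2\times2\pi\alpha^{-1/2}\Z),\qquad \Lambda=\Z^2\times\sqrt\alpha\,\Z,\qquad\Lambda_+=\Lambda\setminus\{0\}.
\]
The volume is $|\T|=(2\pi)^3\alpha^{-1/2}$. Integrals over $\T$ refer to the normalized measure.

Let $f$ solve $-\Delta f+\frac12vf=0$ on $\R^3$ with $f\to1$ at infinity. Then $0\leq f\leq1$ and $1-f=(8\pi|\cdot|)^{-1}*(vf)$. The scattering length $\mathfrak a$ is defined by $8\pi\mathfrak a=\int vf$. Set
\[
g_r=\frac1{|\T|}\int_{\R^3}(vf)(x)e^{-ir\cdot x/N}dx,\qquad g=g_0=\frac{8\pi\mathfrak a}{|\T|},\qquad
\kappa=\frac{16\pi\mathfrak a^2}{|\T|}=\frac{2\pi^2g^2}{\sqrt\alpha}.
\]
We have $|g_r|\leq g$ and $|g_r-g|\lesssim|r|^2/N^2$. By Parseval's identity, $\sum_rg_r^2\lesssim N^3$ on each translate of $\Lambda$.

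Let $a_p^*,a_p$ create and annihilate the plane wave $e^{ip\cdot x}$. Let $\F$ be the bosonic Fock space over $\ell^2(\Lambda_+)$, with vacuum $\vac$ and number operator $\cN$. We add the condensate to a vector $\phi=(\phi^{(n)})_{n\geq0}\in\F$ by the map
\begin{equation}\label{J}
J\phi=\sum_{n\leq N}\frac{\sqrt{N!}}{(N-n)!\,N^{n/2}}(a_0^*)^{N-n}\phi^{(n)}\in L^2_{\rm s}(\T^N),\qquad 1-\frac{\cN^2}N\leq J^*J\leq1 .
\end{equation}
Up to a constant, this is the $N$-particle part of the coherent state construction in \cite{GMM,Kuz}. The pair excitations are created by the Bogoliubov transformation
\[
U=\exp\Big(\frac12\sum_{p\in\Lambda_+}\lambda_p(a_p^*a_{-p}^*-a_pa_{-p})\Big),\qquad\tanh2\lambda_p=-\frac{g_p}{|p|^2+g}.
\]
It satisfies $\tilde a_p:=U^*a_pU=c_pa_p+s_pa_{-p}^*$, where $c_p=\cosh\lambda_p$ and $s_p=\sinh\lambda_p$. The quadratic Hamiltonian is
\[
H_0=\sum_{p\in\Lambda_+}\omega_pa_p^*a_p,\qquad\omega_p=\sqrt{(|p|^2+g)^2-g_p^2}\,,
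\]
and we have
\begin{equation}\label{omega}
\omega_0=0,\qquad\omega_p\geq|p|^2,\qquad|\omega_p-|p|^2-g|+|s_p|+|c_p-1|\lesssim|p|^{-2},\qquad c_ps_p=-\frac{g_p}{2\omega_p}.
\end{equation}

Fix $\theta\in(3/4,1)$ and put
\[
P=N^\theta,\qquad\gamma=P/N .
\]
Let $k\in\Lambda$ with $P\leq|k|\leq2P$, and let $\xi$ be a unit vector in the domain of $\cN^{1/2}$, independent of $N$. We consider normalized initial data with
\begin{equation}\label{data}
\|\ex(0)-JUa_k^*\xi\|\to0\qquad(N\to\infty).
\end{equation}
The simplest example, as we check in Section 6, is one fast atom and $N-1$ atoms at rest:
\begin{equation}\label{pure}
\ex(0)=\frac{1}{\sqrt{(N-1)!}}\,a_k^*(a_0^*)^{N-1}\vac .
\end{equation}
The approximation by pair excitations is
\[
\ap(t)=e^{-itE_N}JUe^{-itH_0}a_k^*\xi ,
\]
where the real number $E_N$, defined in Lemma \ref{normal}, does not depend on $k$ or $\xi$. For the analogous approximations on $\R^3$ and data without fast atoms, the error is bounded by a polynomial in $t$ times $N^{-c}$ if $\beta<1/2$ \cite{Kuz}, and by $Ce^{Ce^{Ct}}N^{-1/8}$ if $\beta=1$ \cite{COS}. We do not use these bounds.

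The limiting object is a Markov process $Z(\tau)$ on finite configurations in $\R^3$, started from a single point $x$. Each point $y$ waits an exponential time of rate $\kappa|y|$, independently of the others, and is then replaced by
\[
y_\pm=\tfrac12(y\pm|y|\sigma),\qquad\sigma\text{ uniformly distributed on }S^2 .
\]
This is an elastic collision with an atom at rest. The energy $\sum|y|^2=|x|^2$ is conserved. Hence the total rate of $n$ points is at most $\kappa|x|\sqrt n$, and there is no explosion. We write $d\sigma$ for the uniform probability measure on $S^2$. The mean density $\mu_\tau=\mathbb E\sum_{y\in Z(\tau)}\delta_y$ solves the hard-sphere Boltzmann equation linearized at $\delta_0$,
\begin{equation}\label{boltz}
\frac d{d\tau}\int\varphi\,d\mu_\tau=\kappa\iint|y|\,\big(\varphi(y_+)+\varphi(y_-)-\varphi(y)\big)\,d\sigma\,d\mu_\tau(y),\qquad\mu_0=\delta_x ,
\end{equation}
for continuous $\varphi$ with $\varphi(0)=0$. Our main theorem identifies this cascade as the limit of the exact evolution.

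\begin{theorem}\label{main}
For almost every $\alpha>0$, and all $v$ and $\theta$ as above, there are $c>0$ and subsets $\mathcal G_N$ of $\{k\in\Lambda:P\leq|k|\leq2P\}$, of relative density $1-O(N^{-c})$, with the following property. Let $k=k_N\in\mathcal G_N$ with $k/P\to x$, and assume \eqref{data}.
\begin{itemize}
\item[(a)] Let $F:\R^3\to[0,1]$ be Lipschitz and equal to $1$ near the origin. Then, locally uniformly in $\tau\geq0$,
\[
\Big\langle\ex(\tau/\gamma),\prod_{j=1}^NF(-i\nabla_{x_j}/P)\,\ex(\tau/\gamma)\Big\rangle\longrightarrow\mathbb E\prod_{y\in Z(\tau)}F(y).
\]
\item[(b)] For the data \eqref{pure}, every $\tau\geq0$ and every continuous $\varphi$ with $|\varphi(y)|\lesssim|y|^2$,
\[
\sum_{p\in\Lambda}\varphi(p/P)\,\|a_p\ex(\tau/\gamma)\|^2\longrightarrow\int\varphi\,d\mu_\tau .
\]
\item[(c)] Locally uniformly in $\tau\geq0$, $\langle\ap(\tau/\gamma),\ex(\tau/\gamma)\rangle\to e^{-\kappa|x|\tau/2}$, and
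\[
\|\ex(\tau/\gamma)-\ap(\tau/\gamma)\|^2\longrightarrow2\big(1-e^{-\kappa|x|\tau/2}\big).
\]
\end{itemize}
\end{theorem}

A condition on the torus cannot be avoided.

\begin{theorem}\label{cube}
Let $\alpha=1$ and $g\notin\Z$. Let $k=k_N\in\Z^3$ be any sequence with $P\leq|k|\leq2P$, and assume \eqref{data} with $\xi=\vac$. Then $|\langle\ex(0),\ex(t)\rangle|\to1$, uniformly for $0\leq t\leq\gamma^{-5/4}$.
\end{theorem}

\noindent\textbf{Remarks.}
{\itshape
\begin{itemize}
\item[(i)] In the time variable $t$ the collision rate is $(N/|\T|)\cdot8\pi(\mathfrak a/N)^2\cdot2|k|$, that is, density times cross section times speed. This is the large-momentum form of Beliaev's rate. Second order perturbation theory in $v$ would give $\int v$ in place of $8\pi\mathfrak a$.
\item[(ii)] Part (a) determines the joint law of all fast momenta at each fixed time. Part (c) shows that, for these data, the approximation by pair excitations holds for $t\ll N/|k|$ and fails at every positive multiple of $N/|k|$.
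\item[(iii)] Pairs with total momentum $k$ have a mean level spacing of order $1/P$. Heuristically, kinetic behavior requires $\gamma\gg1/P$, that is, $\theta>1/2$; compare \cite{AGKL}. We prove nothing for $\theta\leq3/4$ or $\theta=1$, and we do not exhibit an explicit admissible $\alpha$.
\end{itemize}}

The proofs in \cite{GM,Kuz} pass to a reduced dynamics and estimate its forcing term. Here the forcing term has an effect of order one, so it has to be computed. We do this for the resolvent at distance $\gamma$ from the real axis. In Section 3 we count the outcomes of a collision that nearly conserve energy. Generic tori are used for the same purpose in wave turbulence \cite{BGHS,DH}. In Section 4 we replace $H_N$ by an effective cubic Hamiltonian and prove a stability estimate that loses only a power of $\log N$. This allows us, in Section 5, to stop the expansion in collision histories after $(\log\log N)^3$ steps, where all combinatorial factors are harmless. Section 6 completes the proofs of both theorems. The arithmetic input is proved in the Appendix.

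Constants $C,c>0$ may depend on $\alpha,v,\theta$ and on other objects that are fixed as $N\to\infty$, and $N$ is always large. We write $A\preceq B$ for $A\leq(\log N)^CB$, and $\langle u\rangle=(1+|u|^2)^{1/2}$. We set
\[
L=3P,\qquad M=\lceil(\log\log N)^3\rceil,\qquad S=e^{\sqrt{\log N}} .
\]
The following relations will be used without comment:
\[
N^cP^{-1/3}\leq\gamma\leq N^{-c},\qquad P^{-1/2}\leq\gamma^{3/2},\qquad(M!)^C(\log N)^{CM}=S^{o(1)},\qquad S^{CM}=N^{o(1)} .
\]

\ssection{3. A priori estimates for the collision sums}

Given $p\in\Lambda$, we parametrize its splittings $p=p_1+p_2$ in $\Lambda$ by $r$, and measure their energy defect by $\Omega$:
\[
r=\tfrac12(p_1-p_2)\in\tfrac12p+\Lambda,\qquad\Omega=(\omega_{p_1}+\omega_{p_2}-\omega_p)/\gamma .
\]
For a tuple $X$ of momenta, let $\omega(X)$ be the sum of their energies $\omega_p$, and let $\Delta(X)=(\omega(X)-\omega_k)/\gamma$.

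A \emph{history} $\bh$ of length $n$ consists of tuples $X_0=(k),X_1,\dots,X_n$ with entries in $\Lambda_+$ and $\omega(X_j)\leq L^2$. Each $X_j$ arises from $X_{j-1}$ by choosing a position and replacing its entry $p$ by adjacent entries $p_1,p_2$ with sum $p$. The list of chosen positions is part of the history and is called its \emph{shape}. There are $n!$ shapes. A shape defines a binary tree whose leaves are the entries of $X_n$, and the shape and $X_n$ together determine $\bh$. We put
\[
\Delta_j=\Delta(X_j),\qquad W(\bh)=(\gamma P)^{-n}\prod_{j=1}^n\langle\Delta_j\rangle^{-3/2}.
\]
This section is devoted to the following estimates.

\begin{theorem}\label{count}
For almost every $\alpha$ the following holds.
\begin{itemize}
\item[(i)] Fix $C_0$ and consider splittings with $|p_1|,|p_2|\leq C_0P$. Uniformly in $p$ and $u\in\R$, the number of splittings with $|\omega_{p_1}+\omega_{p_2}-u|\leq\gamma$ is $\preceq\gamma P$. It is $\preceq\gamma P/S$ if we also require $|p_1|\leq P/S$. In particular, for $\eta\geq\gamma$,
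\begin{equation}\label{sum}
\sum_{|p_1|,|p_2|\leq C_0P}\frac1{|\omega_{p_1}+\omega_{p_2}-u|+\eta}\preceq P .
\end{equation}
\item[(ii)] There is a set of \emph{good} momenta $p$, contained in $\{P/S\leq|p|\leq L\}$, for which
\begin{equation}\label{self}
\sum_r\Big(\frac1{\gamma(\Omega-i)}-\frac1{2|r|^2+2}\Big)=\frac{i\pi^2|p|}{2\sqrt\alpha}+O(PN^{-c}).
\end{equation}
Moreover, if $p$ is good and $\Phi$ is Lipschitz on $\R^3\times\R$ with $|\Phi(y,u)|+|\nabla\Phi(y,u)|\leq\langle u\rangle^{-2}$, then
\begin{equation}\label{equi}
\sum_r\Phi(r/P,\Omega)=\frac{\pi\gamma|p|}{2\sqrt\alpha}\iint\Phi\Big(\frac{|p|\sigma}{2P},u\Big)\,du\,d\sigma+O(\gamma PN^{-c}).
\end{equation}
The last sum may run over any set of splittings with $0<|p_1|,|p_2|\leq L$ that includes all of them with $|\Omega|\leq P$.
\item[(iii)] Call a history \emph{regular} if all its momenta are good and all $|\Delta_j|\leq S$. There are sets $\mathcal G_N$ of good momenta, with the density stated in Theorem \ref{main}, such that for $k\in\mathcal G_N$ the histories of length at most $M$ satisfy
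\begin{equation}\label{irr}
\sum_\bh W(\bh)\leq S^{o(1)},\qquad\sum_{\bh\text{ not regular}}W(\bh)\leq S^{-1/3}.
\end{equation}
\end{itemize}
\end{theorem}

The proof rests on a lemma about $\Lambda$ alone. Let $R$ be a power of two, $\epsilon=1/100$ and $\delta=R^{-1/3}$. Divide $[-R,R)$ into half-open intervals $I$ of length $\ell$, where $\ell$ is the power of two in $[R^{1-\epsilon},2R^{1-\epsilon})$. Form the boxes $Q=I_1\times I_2\times\sqrt\alpha I_3$, and let $\Lambda_R$ be the part of $\Lambda$ in their union. Fix a smooth probability density $\chi$ supported in $[-1,1]$, and put $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$. For a coset $\mathfrak c\in\Lambda/2\Lambda$ define
\[
D_{Q,\mathfrak c}(u)=\sum_{m\in Q\cap\mathfrak c}\chi_\delta(u-|m|^2)-\frac1{8\sqrt\alpha}\int_Q\chi_\delta(u-|m|^2)\,dm .
\]

\begin{lemma}\label{arith}
For almost every $\alpha$ and all sufficiently large $R$:
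\begin{itemize}
\item[(i)] $\#\{m\in\Lambda_R:m_3\in\sqrt\alpha I,\ ||m|^2-u|\leq\delta\}\leq(\log R)^C\delta\ell$ for all $I$ and $u$.
\item[(ii)] $\sum_{Q,\mathfrak c}\|D_{Q,\mathfrak c}\|_{L^1}\leq R^{3-\epsilon}$.
\item[(iii)] $\sup_u\#\{m\in\Lambda_R:|p\cdot m-u|\leq\delta\}\leq C\delta R^2/|p|+\nu(p)$ for $p\in\Lambda_R\setminus\{0\}$, where $\nu\geq0$ and $\sum_p\nu(p)\leq R^{3+\epsilon}$.
\end{itemize}
\end{lemma}

Lemma \ref{arith} is proved in the Appendix. We apply it with $R$ comparable to $P$, and large enough for the boxes to cover the momenta in question. Then $\delta\leq\gamma N^{-c}$.

\medskip
\noindent\textit{Proof of Theorem \ref{count}.} \textbf{Proof of (i).} There are $O(\gamma^{-3/2})\leq\gamma P/S$ splittings with $\min|p_i|\leq\gamma^{-1/2}$. For the others, \eqref{omega} gives
\[
\omega_{p_1}+\omega_{p_2}=\tfrac12|m|^2+\tfrac12|p|^2+2g+O(\gamma),\qquad m=2r\in\Lambda .
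\]
Apply Lemma \ref{arith}(i) to $O(\gamma/\delta)$ values of $u$ and to all intervals $I$. If $|p_1|\leq P/S$, only $O(P/(S\ell))$ intervals are needed. Summing over windows of width $\gamma$ gives \eqref{sum}.

\textbf{Proof of (ii).} Put $\Omega_0(u)=(u-|p|^2+2g)/(2\gamma)$ and
\[
\mathfrak d(p)=\frac1{\gamma P}\sum_{Q,\mathfrak c}\int|D_{Q,\mathfrak c}(u)|\,\langle\Omega_0(u)\rangle^{-1}du .
\]
We call $p$ good if $P/S\leq|p|\leq L$ and $\mathfrak d(p)\leq P^{-\epsilon/2}$. By Lemma \ref{arith}(i) and (ii), $\sum_{|p|\leq L}\mathfrak d(p)\preceq P^{3-\epsilon}$. So the number of points of this annulus that are not good is $\preceq P^{3-\epsilon/2}$.

Let $p$ be good. Suppose that $|\Phi|+|\nabla\Phi|\lesssim\langle u\rangle^{-1}$ and that $\Phi(y,u)=0$ for $|y|\geq10$. We claim that
\begin{equation}\label{compare}
\sum_r\Phi(r/P,\Omega)=\alpha^{-1/2}\int_{\R^3}\Phi\big(r/P,\Omega_0(4|r|^2)\big)\,dr+O(\gamma PN^{-c}).
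\end{equation}
The terms with $\min|p_i|\leq P^{1/5}$ contribute $O(P^{3/5})$. For the others, $|\Omega-\Omega_0(|m|^2)|\lesssim P^{-2/5}/\gamma\leq N^{-c}$. We replace $\Omega$ by $\Omega_0(|m|^2)$, then freeze the first argument of $\Phi$ on each box $Q\ni m$, and then convolve with $\chi_\delta$ in the variable $|m|^2$. Each step changes a term by $O(N^{-c}\langle\Omega_0\rangle^{-1})$. Both the sum and the integral of $\langle\Omega_0\rangle^{-1}$ are $\preceq\gamma P$, so these changes are admissible on both sides of \eqref{compare}. Since $m$ runs over the coset $p+2\Lambda$, the two sides now differ by $O(\gamma P\mathfrak d(p))$. This proves the claim.

In \eqref{equi} the region $|\Omega|>P$ is negligible by (i), so we may insert a smooth cutoff in $r/P$ and use \eqref{compare}. In the variable $u=\Omega_0(4|r|^2)$ we have $dr=\pi\gamma|r|\,du\,d\sigma$, and $|r|=|p|/2+O(S)$ for $|u|\leq P$. This gives \eqref{equi}.

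For \eqref{self}, split the sum with a smooth cutoff that equals $1$ for $|r|\leq5P$ and $0$ for $|r|\geq10P$. In the inner part, \eqref{compare} applies to the first term, and the sum of the second term differs from its integral by $O(\log P)$. In the outer part we may replace $\Omega$ by $\Omega_0$. The summand then has gradient $O(P^2|r|^{-5})$, so the sum differs from the integral by $O(1)$. With $\lambda=|p|^2/2-g+i\gamma$, the full integral is
\[
\int_{\R^3}\Big(\frac1{2|r|^2-\lambda}-\frac1{2|r|^2+2}\Big)dr=\pi^2\big(1-\sqrt{-\lambda/2}\big)=\frac{i\pi^2|p|}2+O(1).
\]

\textbf{Proof of (iii).} We sum over the splittings in reverse order. By (i), each step costs a factor $\preceq1$, which proves the first bound. A step with $|\Delta_j|>S$, or one that produces a momentum smaller than $P/S$, costs $\preceq S^{-1/2}$. The histories containing such a step therefore have total weight at most $S^{-1/2+o(1)}$.

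Let $W_*(k)$ be the weight of the remaining histories that are not regular. Draw an edge from $p$ to $p_1$ if $p,p_1,p_2$ lie in the annulus $P/S\leq|\cdot|\leq L$ and $|\Omega|\leq2S$. By (i), at most $S^2\gamma P$ edges leave any point. On an edge we have $|2p_1\cdot p_2-g|\leq3S\gamma$. By Lemma \ref{arith}(iii), at most $S^3\gamma P(1+\tilde\nu(p_1))$ edges enter $p_1$, where $\tilde\nu=\nu/(\delta P)$ has sum at most $P^{5/2}$.

Let $(\gamma P)^l\pi_l(p)$ be the number of paths of length $l$ ending at $p$, with arbitrary starting point. The two degree bounds give, by induction on $l$,
\[
\pi_l\leq S^{3l}+\pi_l',\qquad\pi_l'\geq0,\qquad\sum_p\pi'_l(p)\leq lS^{3l}P^{5/2}.
\]
A history counted in $W_*(k)$ contains a momentum that is not good, and the ancestors of this momentum form a path starting at $k$. Once the shape and this path are fixed, each other splitting has at most $S^2\gamma P$ outcomes. Hence
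\[
\sum_kW_*(k)\leq S^{CM}\big(P^{3-\epsilon/2}+P^{5/2}\big).
\]
Let $\mathcal G_N$ consist of those $k$ with $P\leq|k|\leq2P$ and $W_*(k)\leq1/S$. Markov's inequality gives the required density. Every such $k$ is good, since the history of length zero has weight one.\done

We will also need to count the splittings that obey two constraints. The argument is Jarn\'ik's \cite{Ja}.

\begin{lemma}\label{circle}
Let $|y|\geq P/S$, $|p|\lesssim P$ and $u_1,u_2\in\R$. There are $O(P^{2/3})$ points $p_1\in\Lambda$ with
\[
|p_1|\leq L,\qquad|y\cdot p_1-u_1|\lesssim S\gamma,\qquad\big||p_1-p/2|^2-u_2\big|\lesssim S\gamma .
\]
\end{lemma}

\noindent\textit{Proof.} Project along the coordinate axis on which $y$ has its largest component. Let $b$ be the projection of $p_1$, and let $\tilde p(b)$ be the point above $b$ in the plane $y\cdot\tilde p=u_1$. Then $|p_1-\tilde p(b)|\lesssim S^2\gamma/P$. Thus $b$ determines $p_1$, and $\varphi(b):=|\tilde p(b)-p/2|^2=u_2+o(1)$. If $b=\sum t_jb_j$ were a convex combination of other projected points, we would have
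\[
o(1)=\sum t_j\varphi(b_j)-\varphi(b)\geq\sum t_j|b_j-b|^2\geq\min(1,\alpha).
\]
So the projected points are the vertices of a convex lattice polygon of perimeter $O(P)$. If there are $n\geq3$ of them, the edge vectors are $n$ distinct points of a planar lattice, and their total length is $\gtrsim n^{3/2}$.\done

\ssection{4. The singular part of the interaction}

In this section $\alpha$ is any number for which \eqref{sum} holds with $\eta=1$, and $E\in[P^2,5P^2]$. We use the notation
\[
\Pi=\mathbf 1(H_0\leq L^2),\qquad\|\phi\|_{\eta,\pm}=\|(|H_0-E|+\eta)^{\pm1/2}\phi\|,\qquad\sG(z)=(H_N-E_N-z)^{-1}JU .
\]
A vector is \emph{short} if it has $O(\log N)$ particles. On short vectors every fixed power of $\cN$ is $\preceq1$.

A \emph{marked vector} is a family $q=(q_p)\in\ell^2(\Lambda;\F)$. We regard $p$ as the momentum of an additional particle, and define $\|q\|_{\eta,+}$ with $H_0+\omega_p$ in place of $H_0$. We call $q$ \emph{low} if $H_0+\omega_p\lesssim P^2$ on its support. Marked vectors play the role of the charges in the theory of point interactions \cite{DFT}.

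For $w\in\R^3$ and a kernel $K(p_1,p_2,h)$ that is symmetric in $p_1,p_2\in\Lambda_+$, define
\[
(T_w\phi)_p=\frac1{2\sqrt N}\sum_{p_1+p_2=p}e^{ir\cdot w}a_{p_1}a_{p_2}\phi,\qquad
T_K^*q=\frac1{2\sqrt N}\sum_{p_1,p_2}a_{p_1}^*a_{p_2}^*K(p_1,p_2,H_0)\,q_{p_1+p_2}.
\]
We write $T$ when $w=0$ and $T^*$ when $K=1$. All kernels are understood to vanish if $p_1=0$ or $p_2=0$. Finally, let
\begin{gather*}
(b\phi)_p=\mathbf 1(0<|p|\leq2L)\,\tilde a_p\phi,\qquad
G=\frac{\mathbf 1(h+\omega_{p_1}+\omega_{p_2}>L^2)}{h+\omega_{p_1}+\omega_{p_2}-E},\\
\vartheta(p,h)=\frac gN\sum_r\Big(\frac1{2|r|^2+2}-G\Big),\qquad(\vartheta q)_p=\vartheta(p,H_0)q_p .
\end{gather*}
For $h\geq0$ and $h+\omega_p\lesssim P^2$ we have
\begin{equation}\label{G}
0\leq G\lesssim\frac1{|r|^2+P^2},\qquad\Big|\frac1{2|r|^2+2}-G\Big|\lesssim\frac{P^2}{\langle r\rangle^2(|r|^2+P^2)},\qquad|\vartheta|\lesssim\gamma .
\end{equation}
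The effective Hamiltonian acts on the range of $\Pi$ by
\[
\He=H_0+2g\,\Pi\,(T^*b+b^*T+b^*\vartheta b)\,\Pi .
\]
The aim of this section is to show that an approximate solution for $\He$ gives one for $H_N$.

\begin{theorem}\label{stab}
Let $\psi$ and $\phi=\Pi\phi$ be short. Let $|z-E|\leq1$ and $\im z>0$. Then
\begin{gather}
\|\sG(z)\psi\|\preceq\frac{\|\psi\|_{1,-}}{\im z},\label{s1}\\
\|\sG(z)(\He-z)\phi-JU\phi\|\preceq\frac{\gamma^{3/2}\|\phi\|_{1,+}+\gamma^{1/2}\|T\phi\|}{\im z}.\label{s2}
\end{gather}
Suppose further that \eqref{sum} holds with $\eta=\gamma$, that $\psi=\Pi\psi$, and that $z=E+\gamma\zeta$ with $\zeta$ fixed. Then
\begin{equation}\label{s3}
\|\sG(z)\psi-JU\phi\|\preceq\|\phi\|_{\gamma,+}+\gamma^{-1/2}\|(\He-z)\phi-\psi\|_{\gamma,-}.
\end{equation}
\end{theorem}

Two lemmas are needed for the proof.

\begin{lemma}\label{trace}
Let $\eta$ be a value for which \eqref{sum} holds. Let $\phi=\Pi\phi$ be short, let $q$ be short and low, and let $|w|\lesssim1/N$. Then
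\begin{equation}\label{tr}
\|T_w\phi\|+\gamma^{-1}\|(T_w-T)\phi\|\preceq\gamma^{1/2}\|\phi\|_{\eta,+},\qquad
\|\Pi T_K^*q\|_{\eta,-}\preceq\gamma^{1/2}\sup_{|r|\leq L}|K|\;\|q\| .
\end{equation}
Let $K$ be summable in $r$, and let $\|K\|^2$ be the supremum of $\sum_r|K|^2$ over the values $(p,h)$ occurring in $q$. Then $\|T_K^*q\|\preceq N^{-1/2}\|K\|\|q\|$, and
\begin{equation}\label{exch}
(T_wT_K^*q)_p=\frac1{2N}\sum_re^{ir\cdot w}K(p_1,p_2,H_0)q_p+e_p,\qquad\|e\|\preceq(\gamma/N)^{1/2}\|K\|\,\|q\|_{\eta,+}.
\end{equation}
\end{lemma}

\noindent\textit{Proof.} In the momentum representation, an $n$-particle vector satisfies
\[
(T_w\phi)_p(Y)=\frac{\sqrt{n(n-1)}}{2\sqrt N}\sum_re^{ir\cdot w}\phi(p_1,p_2,Y).
\]
Apply Cauchy--Schwarz with the weight $|H_0-E|+\eta$, and use \eqref{sum} and $|e^{ir\cdot w}-1|\lesssim\gamma$. This proves the first part of \eqref{tr}. The argument allows any bounded factor in the sum, so the second part follows by duality.

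Let $q$ have $n$ unmarked particles, and put $u(p_1,p_2,Y)=K(p_1,p_2,\omega(Y))q_{p_1+p_2}(Y)$. Then $T_K^*q$ is the symmetrization of $u$ times $\sqrt{(n+1)(n+2)}/(2\sqrt N)$, which gives the bound on its norm. With $(y_1,\dots,y_{n+2})=(p_1,p_2,Y)$,
\[
(T_wT_K^*q)_p(Y)=\frac1{4N}\sum_re^{ir\cdot w}\sum_{i\neq j}u\big(y_i,y_j,(y_l)_{l\neq i,j}\big).
\]
The terms with $\{i,j\}=\{1,2\}$ give the explicit term in \eqref{exch}. In any other term, exactly two arguments of $q$ vary with $r$, counting the marked one, and their sum stays fixed. We may therefore apply Cauchy--Schwarz with the weight that defines $\|q\|_{\eta,+}$, and use \eqref{sum} again. Each such term has norm $\preceq N^{-1}P^{1/2}\|K\|\|q\|_{\eta,+}$.\done

Put $a_x=\sum_{p\in\Lambda_+}e^{ip\cdot x}a_p$, $\tilde a_x=U^*a_xU$ and $\tilde\cN=U^*\cN U$. For a family $\Phi_{xy}\in\F$ let $\|\Phi\|_V^2=\iint V(x-y)\|\Phi_{xy}\|^2dx\,dy$. On the support of $V$ we write $w=x-y$, so that $|w|\lesssim1/N$. Define
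\[
B_1=\sqrt N(\tilde a_x+\tilde a_y)+a_xa_y,\qquad\cV=\frac12\iint V(x-y)a_x^*a_y^*a_xa_y,\qquad
(\mathcal Eq)_{xy}=2\sqrt N\sum_pe^{ip\cdot(y+w/2)}q_p ,
\]
where $q$ may depend on $w$. Since $\int V\lesssim1/N$, we have $\|\mathcal Eq\|_V\lesssim\sup_w\|q\|$. With $\tilde a_0:=0$,
\begin{equation}\label{B1}
B_1\phi=\mathcal Eq\qquad\text{for}\qquad q_p=\cos(p\cdot w/2)\tilde a_p\phi+(T_w\phi)_p .
\end{equation}
Since $\|V\|_{3/2}\lesssim1$, Sobolev's inequality gives $\cV\lesssim\cN H_0$. We use this on the range of $1-\Pi$, where $H_0\lesssim H_0-E$, and we use \eqref{tr} on the range of $\Pi$. For all short $\phi$ this yields
\begin{equation}\label{V}
\|\cV^{1/2}\Pi\phi\|\preceq\gamma^{1/2}\|\phi\|_{1,+},\qquad\|a_xa_y\phi\|_V\preceq\|\phi\|_{1,+},\qquad\|(B_1-a_xa_y)\phi\|_V\preceq\|\phi\| .
\end{equation}

We also need the following formula, valid for $p\in\Lambda$ and $|w|\lesssim1/N$:
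\begin{equation}\label{poisson}
\sum_{r\in p/2+\Lambda}\frac{g_re^{ir\cdot w}}{2|r|^2+2}=N\big(1-f(Nw)\big)+O(1).
\end{equation}
By Poisson summation, the left side is a sum, with signs, of the periodic translates of $\frac{e^{-|\cdot|}}{8\pi|\cdot|}*N^3(vf)(N\cdot)$ at $w$. The nonzero translates contribute $O(1)$. Removing the factor $e^{-|\cdot|}$ from the remaining term also costs $O(1)$, and \eqref{poisson} follows.

\begin{lemma}\label{normal}
There is $E_N\in\R$ such that $(H_N-E_N)JU=JU\Hr$ on finite-particle vectors in the domain of $H_0$, where
\[
\Hr=H_0+\frac12\iint VB_1^*B_1-2g\tilde\cN+\mathcal R,\qquad\|\mathcal R\phi\|_{1,-}\preceq N^{-1/2}\|\phi\|_{1,+}\quad\text{for short }\phi .
\]
The operator $\Hr-H_0$ changes the particle number by at most $6$ and has norm at most $N^C$ on short vectors.
\end{lemma}

\noindent\textit{Proof.} We first make a non-unitary substitution of the kind introduced by Dyson \cite{Dy}. Let
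\[
J_m\phi=\sqrt{N!}\,N^{-N/2}\sum_{n\leq m}\frac{(\sqrt Na_0^*)^{m-n}}{(m-n)!}\phi^{(n)},\qquad\text{so that }J_N=J .
\]
Then $a_0J_m=\sqrt NJ_{m-1}$ and $a_0^*J_{m-1}=J_m(m-\cN)/\sqrt N$. For $p\neq0$ we have $a_pJ_m=J_{m-1}a_p$ and $a_p^*J_{m-1}=J_ma_p^*$. It follows that
\[
H_NJ=J\Big(\sum|p|^2a_p^*a_p+\frac12\iint VD^*B\Big),
\]
where
\[
B=(\sqrt N+a_x)(\sqrt N+a_y),\qquad D=B-(2\cN+1)+\frac{\cN(\cN+1)}N-\frac{(a_x+a_y)\cN}{\sqrt N}.
\]
We may conjugate by $U$, since $\sum|p|^4s_p^2<\infty$ for each $N$. By \eqref{omega} and \eqref{poisson}, $N+\sum c_ps_pe^{ip\cdot w}=Nf(Nw)+O(1)$. Therefore
\[
U^*BU=B_0+B_1+B_2,\qquad U^*DU=B_0+B_1+B_2+D_2+D_3 .
\]
Here $B_0=Nf(Nw)$ and $D_2=-(2\tilde\cN+1)$, and $D_3$ comes from the last two terms of $D$. The operator $B_2$ is the normal ordered form of $\tilde a_x\tilde a_y-a_xa_y$, plus a bounded real function of $w$.

The coefficients of $\tilde a_x-a_x$ are bounded in $\ell^2$. Each term of $B_2$ contains at most one bare $a_x$ or $a_y$, which may be placed on the right. Hence, for short $\phi$,
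\[
\|B_0\phi\|_V\lesssim N^{1/2}\|\phi\|,\qquad\|B_2\phi\|_V+\|D_2\phi\|_V\preceq N^{-1/2}\|\phi\|,\qquad\|D_3\phi\|_V\preceq N^{-1}\|\phi\| .
\]
In the expansion of $U^*D^*BU$ we keep $B_1^*B_1$, $B_0^2$, and the products of $B_0$ with $B_1,B_2,D_2$ or their adjoints. All other terms form $\mathcal R$, and its bound follows from Cauchy--Schwarz and \eqref{V}.

Since $\int VB_0e^{ip\cdot w}dw=g_p$ and $\int\tilde a_x\,dx=0$, the retained terms containing $B_0$ add up to $\frac12\sum g_p(\tilde a_p\tilde a_{-p}+\tilde a_p^*\tilde a_{-p}^*)-g\tilde\cN$ plus a real constant. By the choice of $U$,
\[
\sum_p(|p|^2+g)\tilde a_p^*\tilde a_p+\frac12\sum_pg_p(\tilde a_p\tilde a_{-p}+\tilde a_p^*\tilde a_{-p}^*)=H_0+\text{const}.
\]
We let $E_N$ be the sum of the constants. The last assertion follows from the explicit formulas and $V\lesssim N^2$.\done

\noindent\textit{Proof of Theorem \ref{stab}.} \textbf{Proof of \eqref{s1}.} We use a Neumann series in weighted spaces, in the spirit of \cite{IO}. The term $\cV$ is not small, so we treat it first, using its sign. Let $z'=E+i\eta$ with $\eta=(\log N)^A$, and let $\varphi=(H_0+\cV-z')^{-1}\psi$. Test the equation for $\varphi$ against
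\[
\varphi'=\frac{H_0-z'}{|H_0-z'|}\Pi\varphi+(1-\Pi)\varphi .
\]
We have $\re\langle\varphi',(H_0-z')\varphi\rangle\gtrsim\|\varphi\|_{\eta,+}^2$. Since $\cV\geq0$ and $\varphi'-\varphi$ lies in the range of $\Pi$, \eqref{V} gives
\[
\re\langle\varphi',\cV\varphi\rangle\geq-\tfrac14\|\cV^{1/2}(\varphi'-\varphi)\|^2\geq-o(1)\|\varphi\|_{\eta,+}^2 .
\]
Thus $\|(H_0+\cV-z')^{-1}\psi\|_{\eta,+}\lesssim\|\psi\|_{\eta,-}$.

Let $\mathcal W=\Hr-H_0-\cV$. By \eqref{V} and Lemma \ref{normal}, $\|\mathcal W\varphi\|_{\eta,-}\preceq\eta^{-1/2}\|\varphi\|_{\eta,+}$ for short $\varphi$, with a power of $\log N$ that does not depend on $A$. For large $A$, each term of the Neumann series in $\mathcal W$ is therefore at most half the preceding one. We stop after $O(\log N)$ terms, so that all terms are short. Their sum $\varphi$ satisfies
\[
\|\varphi\|+\|(\Hr-z')\varphi-\psi\|\lesssim\|\psi\|_{1,-},
\]
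where the remainder is estimated by the last assertion of Lemma \ref{normal}. As $H_N$ is self-adjoint and $\|JU\|\leq1$, we get $\|\sG(z')\psi\|\lesssim\|\psi\|_{1,-}$. The spectral theorem gives $\|\sG(z)\psi\|\lesssim(\eta/\im z)\|\sG(z')\psi\|$, which proves \eqref{s1}.

\textbf{Proof of \eqref{s2}.} Let $\mathfrak e$ be the numerator in \eqref{s2}. We attach the short-range correlations to $\phi$ by setting
\[
q'=T\phi+\vartheta b\phi,\qquad q=b\phi+q',\qquad K=2g_rG,\qquad\hat\phi=\phi-T_K^*q .
\]
The marked vector $q$ is low, and $\|K\|\lesssim P^{-1/2}$. Since $\sum_{|p|\leq2L}\omega_ps_p^2\lesssim P$, we have
\[
\|q'\|\preceq\gamma^{-1/2}\mathfrak e,\qquad\|q\|\preceq\|\phi\|_{1,+},\qquad\|q\|_{1,+}\preceq P^{1/2}\|\phi\|_{1,+}+P\|q'\| .
\]
By Lemma \ref{trace}, $\|\hat\phi-\phi\|\preceq(NP)^{-1/2}\|q\|\preceq\mathfrak e$. Since $\sum_rg_r^2G\lesssim N$, the same lemma gives $\|\hat\phi\|_{1,+}\preceq\|\phi\|_{1,+}$, and so $\|\mathcal R\hat\phi\|_{1,-}\preceq\mathfrak e$.

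By \eqref{poisson}, \eqref{G} and $|g_re^{ir\cdot w}-g|\lesssim\min(1,|r|/N)$,
\[
\frac1{2N}\sum_re^{ir\cdot w}K=1-f(Nw)-\vartheta+O(\gamma^2\log N).
\]
The error in \eqref{exch} is $\preceq N^{-1}\|q\|_{1,+}\preceq\mathfrak e$. Together with \eqref{tr}, this shows that
\[
T_w\hat\phi=T\phi+(f(Nw)-1)q+\vartheta b\phi
\]
up to an error $\preceq\mathfrak e$, uniformly in $w$. Up to such an error we also have $(\cos(p\cdot w/2)\tilde a_p\hat\phi)_p=b\phi$. Indeed, the cosine is $1+O(\gamma^2)$ for $|p|\leq2L$, and $\sum_{|p|>2L}s_p^2\lesssim1/P\leq\gamma^3$. By \eqref{B1} and the definition of $q$,
\begin{equation}\label{contact}
\|B_1\hat\phi-f(Nw)\mathcal Eq\|_V\preceq\mathfrak e .
\end{equation}

Direct computation gives
\[
\frac12\iint VB_1^*f(Nw)\mathcal Eq=T^*_{2g_r}q+2\sum_pg_{p/2}\tilde a_p^*q_p,\qquad(H_0-E)T_K^*q=(1-\Pi)T^*_{2g_r}q .
\]
By \eqref{contact} and the dual form of \eqref{V}, it follows that
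\[
(\Hr-z)\hat\phi=(H_0-z)\phi+\Pi T^*_{2g_r}q+2g\,b^*q-2g\tilde\cN\phi,
\]
up to an error $\preceq\mathfrak e$ in the norm $\|\cdot\|_{1,-}$. Three more replacements have the same cost. By \eqref{tr} we may replace $\Pi T^*_{2g_r}q$ by $2g\Pi T^*b\phi$. By the tail bound on $s_p$ we may replace $\tilde\cN\phi$ by $b^*b\phi$. Since $\|(1-\Pi)b^*q'\|_{1,-}\preceq\|q'\|/P$, we may replace $b^*q'$ by $\Pi b^*q'$. Thus $\|(\Hr-z)\hat\phi-(\He-z)\phi\|_{1,-}\preceq\mathfrak e$. Now use $\sG(z)(\Hr-z)\hat\phi=JU\hat\phi$ and \eqref{s1}.

\textbf{Proof of \eqref{s3}.} We can now use \eqref{tr} with $\eta=\gamma$. It gives $\mathfrak e\preceq\gamma\|\phi\|_{\gamma,+}$. By \eqref{s2}, it remains to show that
\begin{equation}\label{s4}
\|\sG(z)\psi\|\preceq\gamma^{-1/2}\|\psi\|_{\gamma,-}\qquad\text{for all short }\psi=\Pi\psi .
\end{equation}
Let $z'=E+i\eta$ with $\eta=\gamma(\log N)^A$. By \eqref{tr} and \eqref{G}, $\|(\He-H_0)\varphi\|_{\eta,-}\preceq(\gamma/\eta)^{1/2}\|\varphi\|_{\eta,+}$. For large $A$, a Neumann series with $O(\log N)$ terms gives a short $\varphi=\Pi\varphi$ with
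\[
\|\varphi\|_{\gamma,+}\lesssim\|\psi\|_{\gamma,-},\qquad\|(\He-z')\varphi-\psi\|\leq\gamma\|\psi\|_{\gamma,-}.
\]
Applying \eqref{s2} to $\varphi$ proves \eqref{s4} at $z'$. Passing from $z'$ to $z$ costs a factor $O(\eta/\gamma)\preceq1$.\done

\ssection{5. Iterating the collisions}

Let $\alpha$ be as in Theorem \ref{count} and let $k\in\mathcal G_N$. Fix $\zeta=\zeta_1+i\zeta_2$ with $\zeta_2>0$. Fix a \emph{basis vector} $\xi$, by which we mean a normalized monomial in the $a_p^*$ applied to $\vac$. It satisfies $H_0\xi=e_\xi\xi$ with $e_\xi=O(1)$. We take $E=\omega_k+e_\xi$ and $z=E+\gamma\zeta$.

For a tuple $X$, let $a^*(X)$ be the product of the corresponding creation operators, and let
\[
\Gamma(X)=\kappa\sum_{p\in X}\frac{|p|}P,\qquad\varrho(X)=\frac{\mathbf 1(\omega(X)+e_\xi\leq L^2)}{\Delta(X)-\zeta-i\Gamma(X)/2}.
\]
As in \cite{EY}, the expected damping is built into the propagator $\varrho$. With sums over the histories of length $n\leq M$, define
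\begin{gather*}
A(\bh)=\Big(\frac{-g}{\sqrt{\gamma P}}\Big)^n\prod_{j=0}^n\varrho(X_j),\\
\phi_n=\sum_\bh A(\bh)\,a^*(X_n)\xi,\qquad q^{(n)}_p=\sum_\bh A(\bh)\,[a_p,a^*(X_n)]\xi .
\end{gather*}
Thus $q^{(n)}$ is obtained by marking one entry of $X_n$ in all possible ways. A symmetric function of $X$ acts as a multiplication operator on the span of the vectors $a^*(X)\xi$. By construction,
\begin{equation}\label{rec}
\big(H_0-z-\tfrac i2\gamma\Gamma\big)\phi_0=\gamma a_k^*\xi,\qquad\big(H_0-z-\tfrac i2\gamma\Gamma\big)\phi_{n+1}=-2g\,\Pi T^*q^{(n)}.
\end{equation}
For a symmetric function $\sF$ of the rescaled configuration $(y_i)=X/P$, define the gain operator
\[
(\mathcal Q\sF)(y_1,y_2,\dots)=\kappa\sum_i|y_i|\int\sF(\dots,(y_i)_+,(y_i)_-,\dots)\,d\sigma .
\]
The generator of $Z(\tau)$ is $\mathcal Q-\Gamma$. The central statement of this section is that the $\phi_n$ approximate the exact resolvent and obey the resolvent recursion of this generator.

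\begin{theorem}\label{cascade}
For $n<M$ and real symmetric functions $\sF$ that are uniformly bounded and uniformly Lipschitz,
\begin{equation}\label{flux}
\langle\phi_{n+1},(2\zeta_2+\Gamma)\sF\phi_{n+1}\rangle=\langle\phi_n,(\mathcal Q\sF)\phi_n\rangle+O(S^{-c}).
\end{equation}
Moreover, $\|\phi_n\|^2\lesssim e^{-c\sqrt n}+S^{-c}$ for $n\leq M$, and
\begin{equation}\label{res}
\Big\|\gamma\,\sG(z)a_k^*\xi-JU\sum_{n\leq M}\phi_n\Big\|\to0 .
\end{equation}
\end{theorem}

We begin with a basic bound. For a function $u$ on $\Lambda_+^{n+1}$, the vector $\sum_Xu(X)a^*(X)\xi$ has norm at most $\sqrt{(n+C)!}\,\|u\|_{\ell^2}$, and the same holds for marked vectors. At the cost of a factor $S^{o(1)}$, we may therefore fix the shape and estimate coefficients in $\ell^2$. Also,
\begin{equation}\label{AW}
|A(\bh)|^2\leq C^{n+1}W(\bh)\prod_j\langle\Delta_j\rangle^{-1/2}.
\end{equation}
By \eqref{irr}, $\|\phi_n\|+\|q^{(n)}\|\leq S^{o(1)}$, and the histories that are not regular contribute $O(S^{-c})$ to these vectors.

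The next lemma shows that only the pair created last can recombine. Let $m_\sF$ be the multiplication operator on marked vectors given by
\[
m_\sF=-\frac g{N\gamma}\sum_r\sF(X_{n+1}/P)\,\varrho(X_{n+1}),
\]
where $X_{n+1}$ arises from $X_n$ by splitting the marked entry. By \eqref{sum}, $|m_\sF|\preceq\gamma$.

\begin{lemma}\label{noreturn}
For $n$ and $\sF$ as in Theorem \ref{cascade}, $\|T\sF\phi_{n+1}-m_\sF q^{(n)}\|\lesssim\gamma S^{-c}$.
\end{lemma}

\noindent\textit{Proof.} The operator $T$ removes two creation operators from the monomial $a^*(X_{n+1})\xi$, marks their total momentum $p$, and multiplies by $N^{-1/2}$. Removing the pair created in the last step gives exactly $m_\sF q^{(n)}$. We fix the shape and any other choice of two factors. If one of them belongs to $\xi$, the resulting tuple determines $X_{n+1}$. The contribution is then at most $N^{-1/2}S^{o(1)}\leq\gamma N^{-c}$.

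Otherwise we sum over two entries $p_1,p_2$ of $X_{n+1}$, keeping $p=p_1+p_2$ and the other entries fixed. These two entries descend from distinct entries of $X_n$, whose sum is also fixed. Applying \eqref{sum} to both $X_n$ and $X_{n+1}$ gives
\[
\sum_r\langle\Delta_n\rangle^{-1/2}\langle\Delta_{n+1}\rangle^{-1/2}\preceq\gamma P .
\]
By Cauchy--Schwarz, \eqref{AW} and \eqref{irr}, any set of histories that are not regular contributes at most
\[
S^{o(1)}\Big(\frac{\gamma P}N\sum_{\bh\text{ not regular}}W(\bh)\Big)^{1/2}\lesssim\gamma S^{-c}.
\]
We may thus discard or retain such histories as we wish.

\textbf{Case 1: the two leaves are not siblings.} After exchanging them if necessary, $p_2$ does not descend from the sibling of $p_1$. The momentum $y$ of this sibling is then a sum of fixed entries. For a regular history, $|y|\geq P/S$. The step that created $p_1$ and $y$ has $|\Omega|\leq2S$, so that $|2y\cdot p_1-g|\lesssim S\gamma$. The condition $|\Delta_{n+1}|\leq S$ fixes $|p_1-p/2|^2$ up to $O(S\gamma)$. By Lemma \ref{circle} the sum has $O(P^{2/3})$ regular terms. Cauchy--Schwarz bounds their contribution by
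\[
S^{o(1)}N^{-1/2}P^{1/3}=\gamma S^{o(1)}(P^{-1/3}/\gamma)^{1/2}\leq\gamma N^{-c}.
\]

\textbf{Case 2: the two leaves are siblings, created at a step $j\leq n$.} Omit that splitting, keeping $p$ as a leaf. This gives a reduced sequence $X_0',\dots,X_n'$ that does not depend on $r$. For $j\leq l\leq n+1$ we have $\Delta_l=\Delta(X'_{l-1})+\Omega$, where $\Omega=\Delta_j-\Delta_{j-1}$. If $\bh$ is regular, the reduced sequence has good entries and satisfies $|\Delta(X_l')|\leq3S$ for all $l$. We retain exactly the histories whose reduced sequence has these two properties. By Theorem \ref{count}(i), there are at most $(S^2\gamma P)^n$ such sequences.

For each of them, the factor to be summed over $r$ is
\[
\sF(X_{n+1}/P)\prod_{l=j}^{n+1}\frac1{\Omega+\Delta(X'_{l-1})-\zeta-i\Gamma(X_l)/2}.
\]
The energy cutoffs equal one for $|\Omega|\leq P$. This expression has the form $\Phi(r/P,\Omega)$. There are at least two factors in the product, so $|\Phi|+|\nabla\Phi|\leq S^{CM}\langle\Omega\rangle^{-2}$. All poles in $\Omega$ lie in the upper half-plane, and hence $\int\Phi(y,u)\,du=0$ for every $y$. By \eqref{equi}, the sum over $r$ is $O(\gamma PN^{-c})$. The contribution is therefore at most
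\[
S^{o(1)}\,N^{-1/2}\,(\gamma P)^{-(n+1)/2}\cdot\gamma PN^{-c}\cdot(S^2\gamma P)^{n/2}\leq\gamma N^{-c/2}.
\]
This completes the proof.\done

\noindent\textit{Proof of Theorem \ref{cascade}.} \textbf{Step 1: the recursion \eqref{flux}.} Pair the second equation in \eqref{rec} with $\sF\phi_{n+1}$ and take imaginary parts. By Lemma \ref{noreturn},
\[
\frac\gamma2\langle\phi_{n+1},(2\zeta_2+\Gamma)\sF\phi_{n+1}\rangle=-2g\,\langle q^{(n)},(\im m_\sF)\,q^{(n)}\rangle+O(\gamma S^{-c}).
\]
On the right we may keep only the regular histories. For these, \eqref{equi} applies to $S^{-C}\sF\im\varrho$, and the integral of $\im\varrho$ over $\Omega$ is $\pi$. With $y=p/P$, we obtain
\[
-2g\im m_\sF=\frac\gamma2\,\kappa|y|\int\sF(\dots,y_+,y_-,\dots)\,d\sigma+O(\gamma N^{-c}).
\]
The momenta of a regular history do not occur in $\xi$. So the regular part of $q_p^{(n)}$ equals $a_p$ applied to the regular part of $\phi_n$ if $|p|\geq P/S$, and it vanishes otherwise. Summing over $p$ gives \eqref{flux}.

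Now take $\sF=1$ and put $\mathsf f_n=\langle\phi_n,(2\zeta_2+\Gamma)\phi_n\rangle$. We have $\mathcal Q1=\Gamma$, and $\Gamma\leq3\kappa\sqrt{n+1}$ on the support of $\phi_n$. Hence
\[
\mathsf f_{n+1}\leq\big(1-c/\sqrt{n+1}\big)\mathsf f_n+O(S^{-c}),
\]
which proves the bound on $\|\phi_n\|$. We call a quantity \emph{negligible} if it is smaller than every negative power of $\log N$. By the choice of $M$, both $\|\phi_M\|$ and $\|q^{(M)}\|\preceq\|\phi_M\|+S^{-c}$ are negligible.

\textbf{Step 2: the damping.} For a regular history,
\[
m_1+\vartheta=-\frac gN\sum_r\Big(\frac{\varrho(X_{n+1})}\gamma+G-\frac1{2|r|^2+2}\Big).
\]
We compare this with \eqref{self}. Above the energy cutoff, $G$ differs from $\gamma^{-1}(\Omega-i)^{-1}$ by $O(S\gamma(|r|^2+P^2)^{-2})$. Below the cutoff, $\varrho-(\Omega-i)^{-1}$ and its gradient are $O(S^C\langle\Omega\rangle^{-2})$. This difference has both poles in the upper half-plane, so its sum is $O(\gamma PN^{-c})$ by \eqref{equi}. The two terms with $p_1=0$ or $p_2=0$ in \eqref{self} are $O(1/\gamma)$. It follows that
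\[
2g(m_1+\vartheta)=-\frac{i\gamma}2\,\frac{\kappa|p|}P+O(\gamma N^{-c}).
\]
Next, $\sum_p\kappa(|p|/P)a_p^*q_p^{(n)}=\Gamma\phi_n$. By \eqref{omega}, replacing $a_p^*$ by $\tilde a_p^*$ in this sum costs $P^{-1/2}S^{o(1)}$. Together with Lemma \ref{noreturn}, this gives
\begin{equation}\label{damp}
\big\|2g\,\Pi b^*(T\phi_{n+1}+\vartheta q^{(n)})+\tfrac i2\gamma\Gamma\phi_n\big\|\lesssim\gamma S^{-c},\qquad n<M .
\end{equation}

\textbf{Step 3: the slow excitations.} For $0<|p|\leq2L$ we have $(b\phi_n)_p=c_pq_p^{(n)}+\sum_\bh A(\bh)a^*(X_n)\tilde a_p\xi$. Define
\begin{gather*}
q^{\rm s}_p=\mathbf 1(0<|p|\leq S)\sum_{n\leq M}\ \sum_{\bh\text{ regular}}A(\bh)\,a^*(X_n)\tilde a_p\xi,\\
\phi^{\rm s}=-2g\,\Pi(H_0-E-iS^2)^{-1}T^*q^{\rm s}.
\end{gather*}
Since $\sum_{|p|>S}s_p^2\lesssim1/S$, we have
\begin{equation}\label{bphi}
\Big\|\sum_{n\leq M}(b\phi_n-q^{(n)})-q^{\rm s}\Big\|\lesssim S^{-c}.
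\end{equation}
On the support of $q^{\rm s}$ the unmarked energy is $h=E+O(S^2)$. Thus $\|q^{\rm s}\|_{1,+}\leq S^2$ and $h+\omega_{p_1}+\omega_{p_2}-E=2|r|^2+O(S^2)$. Writing $\phi^{\rm s}=-T_K^*q^{\rm s}$, we get $|K|\lesssim(|r|^2+S^2)^{-1}$ and
\[
\frac K{2g}+G-\frac1{2|r|^2+2}=O(S^2\langle r\rangle^{-4}).
\]
Lemma \ref{trace} now gives
\begin{equation}\label{slow}
\|\phi^{\rm s}\|+\|T\phi^{\rm s}+\vartheta q^{\rm s}\|\leq N^{-1/2+o(1)}.
\end{equation}

\textbf{Step 4: proof of \eqref{res}.} Let $\phi=\sum_{n\leq M}\phi_n+\phi^{\rm s}$. By \eqref{rec}, the definition of $\phi^{\rm s}$ and \eqref{tr}, $\|\phi\|_{\gamma,+}\leq\gamma^{1/2}S^{o(1)}$. By Step 1, \eqref{bphi} and \eqref{slow}, the marked vector $q^{\rm e}=b\phi-\sum_{n<M}q^{(n)}-q^{\rm s}$ has negligible norm. Using \eqref{rec}, we find
\begin{align*}
(\He-z)\phi-\gamma a_k^*\xi={}&2g\,\Pi T^*q^{\rm e}+\sum_{n<M}\Big(2g\,\Pi b^*(T\phi_{n+1}+\vartheta q^{(n)})+\tfrac i2\gamma\Gamma\phi_n\Big)+\tfrac i2\gamma\Gamma\phi_M\\
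&+(E+iS^2-z)\phi^{\rm s}+2g\,\Pi b^*\big(T\phi_0+T\phi^{\rm s}+\vartheta q^{\rm s}+\vartheta q^{\rm e}\big).
\end{align*}
By \eqref{tr}, the first term has $\|\cdot\|_{\gamma,-}$ norm $\preceq\gamma^{1/2}\|q^{\rm e}\|$. Every other term has Fock space norm at most $\gamma$ times a negligible quantity, by \eqref{damp}, \eqref{slow} and $\|T\phi_0\|\lesssim N^{-1/2}$. Since $\|\cdot\|_{\gamma,-}\leq\gamma^{-1/2}\|\cdot\|$, the right side of \eqref{s3}, with $\psi=\gamma a_k^*\xi$, is negligible. As $\|\phi^{\rm s}\|\to0$, this proves \eqref{res}.\done

\ssection{6. The kinetic limit}

\noindent\textit{Proof of Theorem \ref{main} (Main result).} \textbf{Step 1: the limit of the resolvent.} Let $\xi$ be a basis vector. Put
\[
\Psi_\xi=JUa_k^*\xi,\qquad\mathsf H_\xi=(H_N-E_N-\omega_k-e_\xi)/\gamma,\qquad u_\xi(\tau)=e^{-i\tau\mathsf H_\xi}\Psi_\xi .
\]
By \eqref{res}, $(\mathsf H_\xi-\zeta)^{-1}\Psi_\xi=JU\sum_n\phi_n+o(1)$ for each $\zeta$ in the upper half-plane.

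Let $\sF_N$ be the operator in (a), and let $\sF$ be the function $\prod_iF(y_i)$. Then $\sF_NJ=J\sF$, where $\sF$ acts on $\F$ as $\prod_pF(p/P)^{a_p^*a_p}$. For large $N$ the momenta in $\xi$ do not affect this product. The factor of $U$ with $|p|\leq cP$ commutes with $\sF$ if $c$ is small. The other factor differs from the identity by $\preceq P^{-1/2}$ on short vectors. Moreover, $\|\cN U\phi\|\lesssim\|(\cN+1)\phi\|$. By \eqref{J}, short vectors of bounded norm therefore satisfy
\begin{equation}\label{iso}
\langle JU\phi',\sF_NJU\phi\rangle=\langle\phi',\sF\phi\rangle+o(1).
\end{equation}
This includes the case $F=1$. If $\xi'$ is a second basis vector, it follows that
\begin{equation}\label{cauchy}
\langle\Psi_{\xi'},(\mathsf H_\xi-\zeta)^{-1}\Psi_\xi\rangle\to\delta_{\xi\xi'}\varrho_0,\qquad\varrho_0=-(\zeta+i\kappa|x|/2)^{-1}.
\end{equation}
Here we used that the regular parts of the vectors $\phi_n$ built from different basis vectors are orthogonal, because they differ in the modes $|p|<P/S$. They remain orthogonal after multiplication by $\sF$.

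Let $\mathcal D=2\zeta_2+\Gamma$. The operator $\mathcal Q\mathcal D^{-1}$ preserves local Lipschitz continuity, and all rescaled configurations lie in a bounded set. For fixed $n$, iterating \eqref{flux} gives
\[
\langle\phi_n,\sF\phi_n\rangle\to|\varrho_0|^2\big((\mathcal Q\mathcal D^{-1})^n\sF\big)(x).
\]
The $\phi_n$ have different particle numbers, and the bound on $\|\phi_n\|$ allows us to sum over $n$. On the other hand, decomposing according to the number of jumps of $Z$ shows that
\[
\mathcal L(\zeta_2):=\int_0^\infty e^{-2\zeta_2\tau}\,\mathbb E\,\sF(Z(\tau))\,d\tau=\sum_{n\geq0}\big(\mathcal D^{-1}(\mathcal Q\mathcal D^{-1})^n\sF\big)(x).
\]
Therefore
\begin{equation}\label{two}
\big\langle(\mathsf H_{\xi'}-\zeta)^{-1}\Psi_{\xi'},\,\sF_N(\mathsf H_\xi-\zeta)^{-1}\Psi_\xi\big\rangle\to\delta_{\xi\xi'}\,|\varrho_0|^2\,(2\zeta_2+\kappa|x|)\,\mathcal L(\zeta_2).
\end{equation}

\textbf{Step 2: proof of (a) and (c).} By \eqref{cauchy}, the spectral measure of $\mathsf H_\xi$ in $\Psi_\xi$ converges weakly to the Cauchy law of half-width $\kappa|x|/2$. In particular these measures are tight. This has two consequences: the functions $u_\xi$ are uniformly equicontinuous, and the tails of $\int\|(\mathsf H_\xi-\zeta)^{-1}\Psi_\xi\|^2d\zeta_1$ are small uniformly in $N$. We may thus integrate \eqref{two} over $\zeta_1$. Since $\int|\varrho_0|^2d\zeta_1=2\pi/(2\zeta_2+\kappa|x|)$, Plancherel's theorem gives
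\[
\int_0^\infty e^{-2\zeta_2\tau}\langle u_{\xi'}(\tau),\sF_Nu_\xi(\tau)\rangle\,d\tau\to\delta_{\xi\xi'}\,\mathcal L(\zeta_2)\qquad\text{for all }\zeta_2>0 .
\]
By the Arzel\`a--Ascoli theorem and the uniqueness of Laplace transforms, this and \eqref{cauchy} imply
\[
\langle u_{\xi'}(\tau),\sF_Nu_\xi(\tau)\rangle\to\delta_{\xi\xi'}\,\mathbb E\,\sF(Z(\tau)),\qquad\langle\Psi_{\xi'},u_\xi(\tau)\rangle\to\delta_{\xi\xi'}\,e^{-\kappa|x|\tau/2},
\]
locally uniformly in $\tau\geq0$. Together with \eqref{iso}, this proves (a) and (c) when $\xi$ is a finite combination of basis vectors. The general case follows by density, since $\|JUa_k^*\xi\|\leq\|(\cN+1)^{1/2}\xi\|$ and the same bound holds for $\|\ap(t)\|$.

\textbf{Step 3: proof of (b).} The vector \eqref{pure} equals $Ja_k^*\vac=JU\tilde a_k^*U^*\vac$. The sequence $(\lambda_p)$ converges in $\ell^2$ as $N\to\infty$, so $U^*\vac$ converges to some $\xi$ in the graph norm of $\cN^{1/2}$. As $c_k\to1$ and $s_k\to0$, condition \eqref{data} holds.

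Let $\mu^N=\sum_p\|a_p\ex(\tau/\gamma)\|^2\delta_{p/P}$. Let $\varphi\geq0$ be Lipschitz and vanish near the origin. Apply (a) with $F=e^{-\lambda\varphi}$, use $u\geq(1-e^{-\lambda u})/\lambda$, and let $\lambda\to0$. This gives $\liminf\int\varphi\,d\mu^N\geq\int\varphi\,d\mu_\tau$. On the other hand, $V\geq0$ and energy conservation give
\[
\int|y|^2d\mu^N\leq\frac{|k|^2+O(N)}{P^2}\to|x|^2=\int|y|^2d\mu_\tau .
\]
Together these imply that $|y|^2\mu^N$ converges weakly to $|y|^2\mu_\tau$. The limit has no atom at the origin, and (b) follows.\done

\noindent\textit{Proof of Theorem \ref{cube}.} The number of representations of $n\geq2$ as a sum of three squares is $O(\sqrt n\log^2n)$, by the class number formulas of Gauss and Dirichlet \cite{Gr}. Hence \eqref{sum} holds with $\eta=1$, and we may use \eqref{s1}, \eqref{s2} and Lemma \ref{trace} with $\eta=1$. Take $E=\omega_k$.

Let $\Pi_1$ be the product of $\Pi$ and the projection onto configurations with all momenta larger than a constant $C_1$. On such configurations with $n+1$ particles and total momentum $k$, the value of $H_0-E$ lies in $ng+2\Z+O(C_1^{-2})$. For $n=1,2$ and large $C_1$, it is bounded away from zero, because $g\notin\Z$. Define
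\begin{gather*}
\phi_0=a_k^*\vac,\qquad q_p^{(n)}=c_pa_p\phi_n,\qquad\phi_{n+1}=-2g\,(H_0-E)^{-1}\Pi_1T^*q^{(n)}\quad(n=0,1),\\
q_p^{\rm s}=\mathbf 1(0<|p|\leq2L)\,s_pa_{-p}^*(\phi_0+\phi_1),\qquad\phi^{\rm s}=-2g\,\Pi(H_0-E-i)^{-1}T^*q^{\rm s},
\end{gather*}
and $\phi=\phi_0+\phi_1+\phi_2+\phi^{\rm s}$. By \eqref{tr}, $\|\phi_n\|_{1,+}\preceq\gamma^{n/2}$, $\|\phi^{\rm s}\|_{1,+}\preceq\gamma^{1/2}$ and $\|T\phi\|\preceq\gamma$. Also $\|(\Pi-\Pi_1)T^*q^{(n)}\|\lesssim N^{-1/2}$, since only $O(1)$ splittings of each momentum are omitted.

If a configuration in $\phi_0+\phi_1$ has energy $E+d$, the corresponding denominators in $\phi^{\rm s}$ equal $2|r|^2-u-i+O(1)$, with a real error and some $u\leq|d|$. The sum of their inverse squared moduli is $\preceq\langle d\rangle^{1/2}$. Hence $\|\phi^{\rm s}\|\preceq N^{-1/2}$. Since $b\phi=q^{(0)}+q^{(1)}+q^{\rm s}+b(\phi_2+\phi^{\rm s})$, these bounds give
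\[
\|(H_0-E)\phi+2g\,\Pi T^*b\phi\|_{1,-}\preceq\gamma^{3/2}.
\]

It remains to compute $T\phi+\vartheta b\phi$. Consider first the part of $T\phi^{\rm s}+\vartheta q^{\rm s}$ that comes from $\phi_0$, and apply \eqref{exch} on each dyadic shell $|p|\sim2^j$. On such a shell $\|K\|\lesssim2^{-j/2}$ and $\|q^{\rm s}\|_{1,+}\lesssim2^{j/2}$, and the explicit term combines with $\vartheta$ to a multiplier $O(|p|/N)$. So this part has norm $\preceq N^{-1/2}$. By \eqref{tr} and \eqref{G}, all remaining terms except $T\phi_1+\vartheta q^{(0)}$ have norm $\preceq\gamma^{3/2}$. The latter is a real multiple of $q^{(0)}$, of size $\preceq\gamma$. We conclude that there is a real $\Sigma$ with
\[
|\Sigma|\preceq\gamma,\qquad\|(\He-E-\Sigma)\phi\|_{1,-}\preceq\gamma^{3/2}.
\]

Put $\mathsf H=H_N-E_N-E-\Sigma$ and $\eta=\gamma^{5/4}$. Applying \eqref{s1} and \eqref{s2} at $z=E+\Sigma+i\eta$ gives
\[
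\|\mathsf H(\mathsf H-i\eta)^{-1}JU\phi\|\preceq\gamma^{1/4}.
\]
For $0\leq t\leq1/\eta$ and real $\lambda$ we have $|e^{-it\lambda}-1|\lesssim|\lambda|/|\lambda-i\eta|$. Since $\|JU\phi-\ex(0)\|\to0$, the theorem follows.\done

\ssection{Appendix. Proof of Lemma \ref{arith}}

We may restrict $\alpha$ to a compact interval in $(0,\infty)$. By the \emph{mean} of a quantity we understand its integral over this interval. If a nonnegative quantity has mean at most $R^{a+o(1)}$, then for almost every $\alpha$ it is at most $R^{a+\epsilon}$ for all large dyadic $R$. This follows from Markov's inequality and the Borel--Cantelli lemma.

Write $e(t)=e^{2\pi it}$, and let $d(n)$ be the number of divisors of $n$. Recall that $d(n)=n^{o(1)}$, and that $n\geq1$ has at most $4d(n)$ representations as a sum of two squares. Let $\Theta(t)=\sum_je(tj^2)$, where $j$ runs over any set of integers in $[-R,R]$. Expanding the square shows that
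\begin{equation}\label{weyl}
\text{the mean of }|\Theta(\alpha t)|^2\text{ is }\lesssim R+\sum_{j^2\neq l^2}\frac1{|t|\,|j^2-l^2|}\lesssim R+\frac{\log^2R}{|t|}.
\end{equation}

\textbf{Proof of (i).} Landreau's inequality \cite{La} states that for each $a>0$ there is $C$ with $d(n)\leq C\sum_{t\mid n,\,t\leq n^a}d(t)^C$ for all $n\geq1$. We apply it to $n=m_1^2+m_2^2\leq2R^2$. For given $m_3$ there is at most one admissible $n$. Hence the number of points to be counted is at most
\[
C+C\sum_{t\leq R^\epsilon}d(t)^C\,\#\big\{j\in I\cap\Z:\operatorname{dist}\big((u-\alpha j^2)/t,\Z\big)\leq\delta/t\big\},
\]
where the first term accounts for $n=0$. Majorizing the condition by a Fej\'er kernel bounds the last cardinality by
\[
C\frac\delta t\Big(\ell+\sum_{1\leq h\leq t/\delta}|\Theta(\alpha h/t)|\Big),
\]
where $\Theta$ is summed over $I$. This bound does not depend on $u$. The terms with $\ell$ contribute at most $(\log R)^C\delta\ell$. By \eqref{weyl}, the other terms, summed over $t$ and over all intervals $I$, have mean at most $R^{1/2+2\epsilon+o(1)}$. Since $R^{1/2+3\epsilon}\leq\delta\ell$, this proves (i).

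\textbf{Proof of (ii).} By Plancherel's theorem,
\[
\|D_{Q,\mathfrak c}\|_{L^2}^2=\int|\hat\chi(\delta t)|^2\,\Big|\sum_{m\in Q\cap\mathfrak c}e(t|m|^2)-\frac1{8\sqrt\alpha}\int_Qe(t|m|^2)\,dm\Big|^2dt .
\]
The box $Q$ is a union of cells of $2\Lambda$, so the sum and the integral differ by $O(|t|R^4)$. The range $|t|\leq R^{-3/2}$ therefore contributes $O(R^{7/2})$.

For $|t|>R^{-3/2}$ we estimate the two terms separately. The integral is a product of three Fresnel integrals and is $O(|t|^{-3/2})$, so it contributes $O(R^3)$. The sum factors as $\Theta_1(t)\Theta_2(t)\Theta_3(\alpha t)$. By \eqref{weyl}, the mean of $|\Theta_3(\alpha t)|^2$ is at most $R^{3/2+o(1)}$. The function $|\Theta_1\Theta_2|^2$ has period one, and by the divisor bound its integral over a period is at most $R^{2+o(1)}$. The sum thus contributes at most $\delta^{-1}R^{7/2+o(1)}=R^{23/6+o(1)}$ to the mean.

The function $D_{Q,\mathfrak c}$ is supported in an interval of length $O(R^2)$, and there are $O(R^{3\epsilon})$ boxes. By Cauchy--Schwarz, the mean of $\sum\|D_{Q,\mathfrak c}\|_{L^1}$ is at most $R^{3-1/12+3\epsilon+o(1)}$. Since $5\epsilon<1/12$, this proves (ii).

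\textbf{Proof of (iii).} Write $p=(l_1,l_2,\sqrt\alpha\,l_3)$, and let $\mathcal F(t)=\sum_j(1-|j|/2R)_+e(jt)\geq0$ be the Fej\'er kernel. Majorize the condition $m\in\Lambda_R$ by these triangular weights. Majorize the condition $|p\cdot m-u|\leq\delta$ by a nonnegative function whose Fourier transform is $O(\delta)$ and supported in $|t|\leq1/\delta$. Uniformly in $u$, the number of points is then at most
\[
C\delta\int_{|t|\leq1/\delta}\mathcal F(tl_1)\,\mathcal F(tl_2)\,\mathcal F(\alpha tl_3)\,dt .
\]
For $|t|\leq c/R$ all three arguments lie in $[-\frac12,\frac12]$. We integrate the factor with the largest $|l_i|$ and bound the other two by $2R$. This range contributes $O(\delta R^2/|p|)$.

Let $\nu(p)$ be the contribution of $|t|>c/R$, and put $\Phi(t)=\sum_{|l|\leq R}\mathcal F(tl)$. Then
\[
\sum_p\nu(p)\lesssim\delta\int_{c/R<|t|\leq1/\delta}\Phi(t)^2\,\Phi(\alpha t)\,dt .
\]
The $n$-th Fourier coefficient of $\Phi$ is $O(R)$ for $n=0$, at most $2d(|n|)$ for $0<|n|\leq2R^2$, and zero otherwise. Hence $\int_0^1\Phi^2\leq R^{2+o(1)}$, and for $|t|>c/R$ the mean of $\Phi(\alpha t)$ is $O(R\log^2R)$. The mean of $\sum\nu(p)$ is therefore at most $R^{3+o(1)}$, which proves (iii).\done

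\ssection{\large References}
{\def\section*#1{}
}

\end{document}
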